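\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\con}{\mathsf{congestion}}
\newcommand{\dil}{\mathsf{dilation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\opt}{\mathrm{opt}^{(h)}}
\newcommand{\hop}{\mathrm{hop}}
\newcommand{\cng}{\mathrm{cong}}
\newcommand{\one}[1]{\mathbb{I}[#1]}
\DeclareMathOperator{\flow}{flow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Nearly Tight Bounds for Hop-Constrained Oblivious Routing}
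\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the competitive ratio of oblivious routing for $(\con+\dil)$, given a bound on the optimum, up to one factor of $\log\log n$. It is $O(\log^2 n/(\log\log n)^2)$ on every network and $\Omega(\log^2 n/(\log\log n)^3)$ on some.

More precisely, for every undirected capacitated graph and all integers $h,k\ge1$, we construct an oblivious routing whose paths have $O(k^2)\cdot h$ hops and whose congestion is within $O(k\,n^{1/k})$ of the best congestion achievable with $h$-hop paths. In particular, the optimal congestion approximation $O(\log n)$ is attained with hop stretch $O(\log^2 n)$. The best previous bounds were $\tilde O(\log^2 n)$ and $\tilde O(\log^5 n)$, respectively. Capacities are arbitrary, and the routing is computable in polynomial time.

We also prove that a quadratic hop stretch is necessary. Congestion approximation $n^{1/k}$ requires hop stretch $\Omega(k^2/\log k)$, and it requires $\Omega(k^2)$ when $k\le\sqrt{\log n}$. So no scheme has logarithmic hop stretch together with polylogarithmic congestion approximation.
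\end{abstract}

\section{Introduction and Related Work}
This paper is about the cost of choosing routes in a network without coordination. The setting is the following.

\begin{center}
\begin{minipage}{0.85\textwidth}
\emph{Packets appear at the nodes of an undirected $n$-node network, each with its own destination. A packet picks its path at random, knowing the network but not the other packets. An edge takes one time unit to cross and carries a limited number of packets at once. How much longer does delivery take than it would with centrally planned paths?}
\end{minipage}
\end{center}

Ghaffari, Haeupler, and Zuzic~\cite{GHZ} showed that the loss is at most polylogarithmic, provided the packets know an estimate of the optimal time. We show that the correct power of the logarithm is two. We first recall how the question is formalized and what was known about it.

\subsection{Background on routing}
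\paragraph{Congestion and dilation:} The $\dil$ of a set of paths is the largest number of edges on one of them. Its $\con$ is the largest number of paths through one unit-capacity edge. By a theorem of Leighton, Maggs, and Rao~\cite{LMR}, the best schedule along given simple paths takes time $\Theta(\con+\dil)$. We therefore study only the choice of paths.

\paragraph{Oblivious routing with a hop constraint:} A \textbf{routing scheme} fixes a distribution $R_{s,t}$ over $s$--$t$ paths for each pair of nodes, and every packet samples from the distribution of its pair. A single scheme cannot be competitive for all values of the optimal dilation, so the scheme is given a hop bound $h$~\cite{GHZ}. It has \emph{hop stretch} $\beta$ if its paths have at most $\beta h$ hops. It has \emph{congestion approximation} $\alpha$ if, for every demand, its congestion is at most $\alpha$ times the best possible with $h$-hop paths.

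\subsection{Prior work on oblivious routing}
\paragraph{Congestion alone:} R\"acke~\cite{Racke} achieved $\alpha=O(\log n)$ with no bound on path lengths. This is optimal already on grids~\cite{BL,MMVW}. Since $h=n$ is allowed, the lower bound $\alpha=\Omega(\log n)$ also applies in the hop-constrained setting, whatever the hop stretch.

\paragraph{Congestion and dilation:} The routing of~\cite{GHZ} is built from the partial tree embeddings of Haeupler, Hershkowitz, and Zuzic~\cite{HHZ}. Filtser~\cite{Filtser} and, recently, Filtser and Zuzic~\cite{FZ} improved these embeddings. Corollary~3 of the latter paper gives the best previous routing; see Table~\ref{tab}. Haeupler, R\"acke, and Ghaffari~\cite{HRG} obtained compact routing tables with subpolynomial guarantees from hop-constrained expander decompositions.

\paragraph{Lower bounds:} Routings given by distributions over complete tree embeddings cannot have good guarantees~\cite{GHZ}, and the partial embeddings of~\cite{FZ} are nearly optimal as embeddings. Neither fact constrains general routing schemes. To our knowledge, $\alpha=\beta=O(\log n)$ had not been ruled out.

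\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
Hop stretch & Congestion approximation & Reference\\
\hline
$O(\log^7 n)$ & $O(\log^2 n\cdot\log^2(h\log n))$ & \cite{GHZ}\\
$\tilde O(\log^5 n)$ & $\tilde O(\log^2 n)$ & \cite{FZ}\\
\hline
$O(\log^2 n)$ & $O(\log n)$ & Theorem~\ref{thm:upper}\\
$O(\log^2 n/(\log\log n)^2)$ & $O(\log^{3/2}n)$ & Theorem~\ref{thm:upper}\\
$\Omega(\log^2 n/(\log\log n)^3)$ & any $\mathrm{poly}(\log n)$ & Theorem~\ref{thm:lower}\\
$\Theta((\log n/\log\alpha)^2)$ & $2^{\sqrt{\log n}}\le\alpha\le n$ & Theorems~\ref{thm:upper} and~\ref{thm:lower}\\
\hline
\end{tabular}
\caption{Bounds for $h$-hop oblivious routing. The first two rows assume polynomially bounded capacities, and $\tilde O$ hides powers of $\log\log n$.}\label{tab}
\end{table}

\subsection{Our contribution}
We give a new routing and a lower bound that holds for all routing schemes.

\begin{theorem}[Informal]
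Every undirected capacitated graph has, for every $h$, an oblivious routing with hop stretch $O(\log^2 n)$ and congestion approximation $O(\log n)$. For $\log^2 n\le\alpha\le n$ and $k=\log n/\log\alpha$, hop stretch $O(k^2)$ suffices for congestion approximation $\alpha$. Hop stretch $\Omega(k^2/\log k)$ is necessary, and $\Omega(k^2)$ is necessary if $\alpha\ge2^{\sqrt{\log n}}$.
\end{theorem}

The formal statements are Theorems~\ref{thm:upper} and~\ref{thm:lower}. For example, congestion approximation $n^{\varepsilon}$ costs hop stretch $\Theta(1/\varepsilon^2)$. Corollary~\ref{cor:cd} gives the consequence for $\con+\dil$. We do not determine the exact power of $\log\log n$. The remaining gap is a factor $\log\log n$ for $\con+\dil$, and a factor $(\log\log n)^3$ in the hop stretch if one insists on $\alpha=O(\log n)$.

\paragraph{Origins of the techniques:} The upper bound uses several known ideas. Passing from capacities to edge weights by duality is due to R\"acke~\cite{Racke}, and the linear certificate of competitiveness is a hop-constrained form of the one of Applegate and Cohen~\cite{AC}. The metrics that mix hops and weights come from~\cite{HHZ}. Choosing centers with exponentially decaying probabilities is close to random-shift clustering~\cite{MPX} and to the exponential mechanism~\cite{MT}. Routing through centers at growing scales is standard in $\ell_1$-oblivious routing~\cite{Li,RGHZL,KPR}, and a telescoping sum over scales underlies the $O(\log n)$ bound of~\cite{FRT}. What we add is a charging argument that tolerates a multiplicative change in the distribution of centers. It makes tree embeddings, excluded nodes, and the correction of failed routes unnecessary. In the lower bound we fix an edge and then choose the sources that favor it, as Azar et al.~\cite{Azar} do for directed graphs.

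\section{Preliminaries}
\paragraph{General:} Logarithms are binary unless written $\ln$, and $\one{\cdot}$ is the indicator of a condition. The network $G=(V,E,c)$ is a connected undirected graph with $n\ge2$ nodes and capacities $c:E\to\R_{>0}$. Parallel edges are merged by adding their capacities, so $|E|\le n^2/2$. Inequalities between vectors are coordinatewise. In any graph, $N[S]$ is the set $S$ together with its neighbors.

\paragraph{Paths and flows:} Paths need not be simple. For a path $p$, let $\hop(p)$ be its number of edges, and let $\flow(p)\in\R_{\ge0}^E$ count its traversals of each edge. For weights $w\in\R^E_{>0}$ we write $w(p)=w\cdot\flow(p)$. Deleting cycles from a path increases neither its hops nor any coordinate of its flow.

\paragraph{Demands and routings:} We use the definitions of~\cite{GHZ}. A \textbf{demand} is a matrix $\calD\in\R_{\ge0}^{V\times V}$, and
\[
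\flow(\calD,R)=\sum_{s,t}\calD_{s,t}\,\E_{p\sim R_{s,t}}[\flow(p)],\qquad \cng(\calD,R)=\max_{e\in E}\frac{\flow(\calD,R)_e}{c_e}.
\]
Let $\opt(\calD)$ be the least congestion of a routing of $\calD$ on paths of at most $h$ hops. A pair $s\ne t$ is \textbf{admissible} if it is joined by such a path. Demand on any other pair of distinct nodes makes $\opt$ infinite, so we specify routings only on admissible pairs.

\begin{definition}
A routing scheme $R$ is an \textbf{$h$-hop oblivious routing} with \textbf{hop stretch} $\beta$ and \textbf{congestion approximation} $\alpha$ if all its paths have at most $\beta h$ hops and $\cng(\calD,R)\le\alpha\cdot\opt(\calD)$ for every demand $\calD$.
\end{definition}

Our lower bound needs only very simple demands. In a unit-capacity graph, call a demand \textbf{$h$-disjoint} if it is a multiset of pairs that can be joined by edge-disjoint paths of at most $h$ hops. Such a demand has $\opt(\calD)\le1$.

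\section{Upper and Lower Bounds: A Technical Overview}
The two main theorems are as follows.

\begin{theorem}\label{thm:upper}
For every capacitated graph and all integers $h,k\ge1$, there is an $h$-hop oblivious routing with hop stretch $O(k^2)$ and congestion approximation $O(k\,n^{1/k})$. It can be computed in deterministic polynomial time. For $k=\lceil\log n\rceil$ the guarantees are $O(\log^2n)$ and $O(\log n)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There are constants $k_0,\varepsilon_0>0$ such that the following holds whenever $\alpha\ge2$ and $k:=\log n/\log\alpha\ge k_0$. There are a simple unit-capacity graph on at most $n$ nodes and an integer $h$ such that every scheme $R$ that routes all $h$-disjoint demands with congestion at most $\alpha$ has an admissible pair $s,t$ with
\[
\E_{p\sim R_{s,t}}[\hop(p)]\ \ge\ \varepsilon_0\,\frac{k^2}{\log k}\cdot h .
\]
If $\alpha\ge2^{\sqrt{\log n}}$, the right-hand side can be replaced by $\varepsilon_0k^2\cdot h$.
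\end{theorem}

Say that a scheme is \textbf{$\kappa$-competitive for budget $T$} if the following holds: whenever a list of packets has paths with $\con+\dil\le T$, sampling the paths independently from the scheme gives $\E[\con+\dil]\le\kappa T$.

\begin{corollary}\label{cor:cd}
For every simple unit-capacity graph and every integer budget, some scheme is $O(\log^2n/(\log\log n)^2)$-competitive. For every large $n$, there are such a graph on at most $n$ nodes and a budget for which every scheme has $\kappa=\Omega(\log^2n/(\log\log n)^3)$.
\end{corollary}

We outline the two arguments below. Section~\ref{sec:upper} constructs the routing, Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:comp} gives the algorithm. The corollary is derived in Appendix~\ref{app}.

\subsection{An overview of the routing}
By duality, it suffices to treat one weight function $w$ at a time. We must assign to each edge $f$ a flow $g_f$ of weight at most $\alpha w_f$, so that the $s$--$t$ route is dominated by $\sum_{f\in P}g_f$ for \emph{every} $h$-hop $s$--$t$ path $P$.

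At each weight scale $\Delta$, a node picks a random center. The probability of a center decays exponentially with its distance in the metric with edge lengths $1/h+w_e/\Delta$. The route climbs from $s$ through centers of increasing scales, stops near the scale of the lightest $h$-hop $s$--$t$ path, and descends to $t$.

Now let $P$ be any $h$-hop $s$--$t$ path, and let $\Delta$ be a scale that the route climbs from. Then $P$ has a prefix of weight at least $\Delta$ whose edges all start at constant distance from $s$. Their starting nodes have the same distribution of centers as $s$, up to a factor $n^{O(1/k)}$. So each edge $f$ of the prefix can pay for a $w_f/\Delta$ share of this leg of the route. The centers of different nodes never need to coincide. Only $O(k)$ scales matter, and each leg has $O(k)\cdot h$ hops.

\subsection{Why the hop stretch is quadratic}
The hard network is a family of rooted trees, one for each point of a space $Y$, with every root joined to a common sink. Links between leaves, of length $h/2$, let a packet move to a neighboring point of $Y$. An optimal routing uses at most one link per packet and then climbs a tree.

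An oblivious packet must hide its origin whenever it climbs to a new level, since otherwise an adversary can select many sources that favor the same edge. To make hiding expensive, each leaf carries one \emph{lock} per level. A lock is a partition of $Y$, and until the packet reaches the lock's level, it cannot leave its part. Once it has reached that level, it has to move about $k$ links away from the part, or its position would reveal the lock. This work cannot be done in advance, and so it is repeated on each of about $k$ levels.

\section{Constructing the Routing}\label{sec:upper}
We first reduce the theorem to a statement about edge weights (Section~\ref{sec:covers}). We then analyze the random centers (Section~\ref{sec:centers}) and assemble the routes (Section~\ref{sec:routes}).

\subsection{Covers and duality}\label{sec:covers}
\begin{definition}
A \textbf{cover} of a scheme $R$ is a family of vectors $g_f\in\R_{\ge0}^E$, one for each edge $f$, such that
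\begin{equation}\label{eq:cover}
\E_{p\sim R_{s,t}}[\flow(p)]\le\sum_{f\in P}g_f
\end{equation}
for every admissible pair $s,t$ and every simple $s$--$t$ path $P$ with at most $h$ hops.
\end{definition}

\begin{lemma}\label{lem:dual}
Suppose that for every $w\in\R_{>0}^E$ there is a scheme with hop stretch $\beta$ and a cover satisfying $w\cdot g_f\le\alpha w_f$ for all $f$. Then there is a scheme with hop stretch $\beta$ and a cover satisfying $\sum_fc_fg_f\le\alpha c$. Any scheme with a cover of the latter kind has congestion approximation $\alpha$.
\end{lemma}
\begin{proof}
\textbf{Existence.} There are finitely many paths with at most $\beta h$ hops, so the pairs $(R,g)$ in which $R$ has hop stretch $\beta$ and $g$ covers $R$ form a polyhedron. Let $K$ be the set of $z\in\R^E$ such that $z\ge\sum_fc_fg_f$ for some such pair. It is a nonempty, upward closed polyhedron inside $\R_{\ge0}^E$.

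Suppose $\alpha c\notin K$. Then there are $w\in\R^E$ and $\eta>0$ with $w\cdot z\ge\alpha\,w\cdot c+\eta$ for all $z\in K$. Upward closure gives $w\ge0$. Adding a small constant to every coordinate of $w$ makes $w$ positive and keeps $w\cdot z>\alpha\,w\cdot c$ on $K$. But the hypothesis, applied to this $w$, gives a point $z=\sum_fc_fg_f$ of $K$ with $w\cdot z\le\alpha\,w\cdot c$. This is a contradiction.

\medskip
\textbf{Congestion.} Let $R^*$ be an optimal $h$-hop routing of a demand $\calD$, supported on simple paths. Average \eqref{eq:cover} over $P\sim R^*_{s,t}$, multiply by $\calD_{s,t}$, and sum over all pairs. This gives
\[
\flow(\calD,R)\le\sum_f\flow(\calD,R^*)_f\;g_f\le\opt(\calD)\sum_fc_fg_f\le\alpha\cdot\opt(\calD)\cdot c.\qedhere
\]
\end{proof}

\subsection{Random centers}\label{sec:centers}
Fix $w\in\R_{>0}^E$ and set
\[
B=2n^{1/(2k)},\qquad\theta=\frac{\ln n}{32k},\qquad\rho=64k,\qquad\Delta_i=B^i\quad(i\in\Z).
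\]
Let $d_i$ be the shortest-path metric for the edge lengths $1/h+w_e/\Delta_i$. Note that $d_{i+1}\le d_i$. For all $v,x\in V$, fix a $d_i$-shortest path $P_i(v,x)$. It is simple, has at most $h\,d_i(v,x)$ hops, and has weight at most $\Delta_id_i(v,x)$. Define
\[
Z_i(v)=\sum_{x\in V}e^{-\theta d_i(v,x)},\qquad\mu_i^v(x)=\frac{e^{-\theta d_i(v,x)}}{Z_i(v)},\qquad W_i(v)=\E_{x\sim\mu_i^v}[w(P_i(v,x))].
\]
We have $1\le Z_i(v)\le n$. We use two truncations of $\mu_i^v$:
\begin{itemize}
\item $\nu_i^v$ is $\mu_i^v$ conditioned on $d_i(v,x)\le\rho$. Routes are sampled from it.
\item $\bar\mu_i^v(x)=\mu_i^v(x)\cdot\one{d_i(v,x)\le\rho+4}$, with no normalization. The cover is built from it.
\end{itemize}

\begin{lemma}[Nearby nodes have comparable centers]\label{lem:smooth}
If $d_i(u,v)\le4$, then $\nu_i^u\le2e^{8\theta}\,\bar\mu_i^v$.
\end{lemma}
\begin{proof}
The nodes $x$ with $d_i(u,x)>\rho$ have $\mu_i^u$-measure at most $ne^{-\theta\rho}=1/n\le1/2$. Hence $\nu_i^u\le2\mu_i^u$. By the triangle inequality, replacing $u$ by $v$ changes each term $e^{-\theta d_i(u,x)}$, and thus also their sum, by a factor of at most $e^{4\theta}$. So $\mu_i^u\le e^{8\theta}\mu_i^v$. Finally, every $x$ in the support of $\nu_i^u$ has $d_i(v,x)\le\rho+4$.
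\end{proof}

\begin{lemma}[The weights telescope]\label{lem:tele}
Every node $v$ satisfies $\sum_{i\in\Z}W_i(v)/\Delta_i\le64k$.
\end{lemma}
\begin{proof}
Measure $P_i(v,x)$ with the edge lengths of scale $i+1$. Since $B\ge2$, we get
\[
d_{i+1}(v,x)\le d_i(v,x)-\frac{w(P_i(v,x))}{2\Delta_i}.
\]
By Jensen's inequality,
\[
\frac{Z_{i+1}(v)}{Z_i(v)}\ge\E_{x\sim\mu_i^v}\Big[\exp\frac{\theta\,w(P_i(v,x))}{2\Delta_i}\Big]\ge\exp\frac{\theta\,W_i(v)}{2\Delta_i}.
\]
The product of the left-hand sides over any finite interval of indices is at most $n$. So the sum in the statement is at most $2\ln n/\theta=64k$.
\end{proof}

\paragraph{Legs:} Let $Q(x,y)$ be a fixed path of least weight among the $x$--$y$ paths with at most $(2\rho+8)h$ hops, if there is one. If $\bar\mu_i^v(x)>0$ and $\bar\mu_{i+1}^v(y)>0$, the path formed by $P_i(v,x)$ and $P_{i+1}(v,y)$ is a candidate. Then $Q(x,y)$ exists and has weight at most $w(P_i(v,x))+w(P_{i+1}(v,y))$. We may therefore define
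\begin{equation}\label{eq:F}
F_i(v)=\sum_{x,y}\bar\mu_i^v(x)\,\bar\mu_{i+1}^v(y)\flow(Q(x,y)),\qquad\text{and}\qquad w\cdot F_i(v)\le W_i(v)+W_{i+1}(v).
\end{equation}
It matters here that $Q(x,y)$ does not depend on the node that sampled $x$ and $y$.

\subsection{Putting it together: the routes and their cover}\label{sec:routes}
Algorithm~\ref{alg} defines the scheme $R^w$ for the weights $w$.

\begin{algorithm}[h]
\caption{Sample a path from $R^w_{s,t}$ for an admissible pair $s,t$.}\label{alg}
\begin{algorithmic}[1]
\STATE Let $\delta$ be the least weight of an $s$--$t$ path with at most $h$ hops.
\STATE Choose $I$ with $\Delta_{I-1}\le\delta<\Delta_I$, and let $J=I-6k-1$.
\STATE Independently sample $x_i\sim\nu_i^s$ for $J\le i\le I$ and $y_i\sim\nu_i^t$ for $J\le i<I$. Set $y_I=x_I$.
\STATE Let $p_s$ be the concatenation of $P_J(s,x_J),\,Q(x_J,x_{J+1}),\dots,Q(x_{I-1},x_I)$.
\STATE Let $p_t$ be the concatenation of $P_J(t,y_J),\,Q(y_J,y_{J+1}),\dots,Q(y_{I-1},y_I)$.
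\STATE Return $p_s$ followed by the reverse of $p_t$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:weighted}
The scheme $R^w$ has hop stretch $O(k^2)$ and a cover with $w\cdot g_f\le O(k\,n^{1/k})\cdot w_f$ for all $f$.
\end{lemma}
\begin{proof}
\textbf{Hop stretch.} The choice of $I$ gives $d_I(s,t)\le1+\delta/\Delta_I\le2$. So $d_I(t,y_I)\le\rho+2$, and all the legs in the algorithm exist. The returned path has at most $2\rho h+2(6k+1)(2\rho+8)h=O(k^2)\cdot h$ hops.

\medskip
\textbf{Construction of the cover.} Let $b_f\in\R^E$ be the indicator of the edges $e$ with $w_e\le w_f/n^2$. Define
\[
g_f=2b_f+4e^{16\theta}\,w_f\sum_{v\in f}\ \sum_{i\in\Z}\frac{F_i(v)}{\Delta_i},
\]
where $v$ runs over the two endpoints of $f$. We have $2w\cdot b_f\le w_f$. By \eqref{eq:F} and Lemma~\ref{lem:tele},
\[
\sum_i\frac{w\cdot F_i(v)}{\Delta_i}\le(1+B)\cdot64k\le192k\,n^{1/(2k)}.
\]
In particular the series converge, because $w$ is positive. Since $e^{16\theta}=n^{1/(2k)}$, we obtain $w\cdot g_f\le(1+1536k\,n^{1/k})\,w_f$.

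It remains to prove \eqref{eq:cover}. Fix a simple path $P=(s=v_0,\dots,v_q=t)$ with $q\le h$, and write $f_j=\{v_{j-1},v_j\}$. Note that $w(P)\ge\delta$.

\medskip
\textbf{The two end segments.} The heaviest edge $f$ of $P$ has $w_f\ge\delta/n$. Every edge of $P_J(s,x_J)$ and $P_J(t,y_J)$ has weight at most
\[
\rho\Delta_J=\frac{64k\,\Delta_{I-1}}{64^kn^3}\le\frac{\delta}{n^3}\le\frac{w_f}{n^2}.
\]
Both segments are simple, so their total flow is at most $2b_f$.

\medskip
\textbf{The legs of $p_s$.} Fix $i$ with $J\le i<I$. As $w(P)\ge\Delta_i$, there is a least $a$ with $w_{f_1}+\dots+w_{f_a}\ge\Delta_i$. For $j\le a$, the part of $P$ from $s$ to $v_{j-1}$ has at most $h$ hops and weight less than $\Delta_i$. Thus $d_{i+1}(s,v_{j-1})\le d_i(s,v_{j-1})\le2$. The centers $x_i$ and $x_{i+1}$ are independent, so Lemma~\ref{lem:smooth} gives
\[
\E[\flow(Q(x_i,x_{i+1}))]\le4e^{16\theta}F_i(v_{j-1})\qquad\text{for each }j\le a.
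\]
The coefficients $w_{f_j}/\Delta_i$ with $j\le a$ sum to at least one. Hence
\begin{equation}\label{eq:sside}
\E[\flow(Q(x_i,x_{i+1}))]\le4e^{16\theta}\sum_{j=1}^q\frac{w_{f_j}}{\Delta_i}\,F_i(v_{j-1}).
\end{equation}

\textbf{The legs of $p_t$.} Reading $P$ backwards, the same argument gives
\begin{equation}\label{eq:tside}
\E[\flow(Q(y_i,y_{i+1}))]\le4e^{16\theta}\sum_{j=1}^q\frac{w_{f_j}}{\Delta_i}\,F_i(v_j).
\end{equation}
The only change is at $i=I-1$, where $y_I$ is drawn from $\nu_I^s$. The nodes $v$ used in the argument satisfy $d_I(s,v)\le d_I(s,t)+d_I(t,v)\le4$, so Lemma~\ref{lem:smooth} still applies.

Inequalities \eqref{eq:sside} and \eqref{eq:tside} use different endpoints of each $f_j$. Summing them over $i$ and adding the end segments proves \eqref{eq:cover}.
\end{proof}

Lemmas~\ref{lem:dual} and~\ref{lem:weighted} prove the existence statement of Theorem~\ref{thm:upper}.

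\section{The Lower Bound}\label{sec:lower}
We isolate the properties of the space $Y$ that the argument needs and turn any such space into a hard network (Section~\ref{sec:tower}). We then give two spaces. The first yields the tight bound for large $\alpha$ (Section~\ref{sec:matrices}), and the second works for every $\alpha$ (Section~\ref{sec:expanders}).

\subsection{From lock systems to hard networks}\label{sec:tower}
Let $H$ be a graph on a finite set $Y$. A \textbf{lock} $u$ is a partition of $Y$, and $u(x)$ is the part containing $x$. For a tuple of locks $\sigma=(u_1,\dots,u_L)$, let $H_\sigma$ be the spanning subgraph of $H$ with those edges $\{x,v\}$ for which $u_j(x)=u_j(v)$ for all $j$. Let $N_\sigma[\cdot]$ denote closed neighborhoods in $H_\sigma$.

\begin{definition}
For positive integers $A,L,r$, an \textbf{$(A,L,r)$-lock system} consists of a graph $H$ on $Y$, a finite nonempty multiset $U$ of locks, and a set $C_y\subseteq Y$ for each $y\in Y$, with two properties.
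\begin{enumerate}
\item \textbf{Separation.} If $x\notin C_y$, then a uniformly random $u\in U$ satisfies $\dist_H(y,u(x))<r$ with probability at most $1/A$.
\item \textbf{Expansion.} For all $y\in Y$, $\sigma\in U^L$, and $S\subseteq C_y$, we have $|N_\sigma[S]|\ge A|S|$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tower}
Given an $(A,L,r)$-lock system, let $h=2(L+1)$. There is a simple unit-capacity graph on at most $4L|Y|^2|U|^L$ nodes with the following property. If a scheme $R$ routes every $h$-disjoint demand with congestion at most $A/4$, then some admissible pair has $\E_{p\sim R_{s,t}}[\hop(p)]\ge(Lr/4)\cdot h$.
\end{lemma}
\begin{proof}
\textbf{The graph.} For $0\le i\le L$, the nodes of level $i$ are the tuples $(y;u_{i+1},\dots,u_L)\in Y\times U^{L-i}$. We call $y$ the \emph{position} of the node. Level $L+1$ consists of a single sink $t$. Each node of level $i<L$ has an \emph{up-edge} to the node obtained by deleting $u_{i+1}$. Each node of level $L$ has an up-edge to $t$. Thus every position has its own tree, with leaves $(y;\sigma)$ for $\sigma\in U^L$.

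For each $\sigma\in U^L$ and each ordered pair $(x,v)$ adjacent in $H_\sigma$, add a \emph{link}: a path of $L+1=h/2$ edges from $(x;\sigma)$ to $(v;\sigma)$, with new interior nodes. The number of nodes is at most
\[
1+(L+1)|Y||U|^L+L|Y|^2|U|^L\le4L|Y|^2|U|^L.
\]
Every leaf forms an admissible pair with $t$.

\medskip
\textbf{Counting links.} Consider any path from a leaf $(x;u_1,\dots,u_L)$ to $t$. For $0\le i\le L$, let $y_i$ be its position when it first takes an up-edge from level $i$ to level $i+1$. These $L+1$ moments occur in order of $i$.

Until it first reaches level $i\ge 1$, the path uses only links and up-edges between levels below $i$. All these moves preserve the labels $u_i,\dots,u_L$, and they keep the position inside $u_i(x)$. This has two consequences for $1\le i\le L$. First, $y_{i-1}\in u_i(x)$. Second, applying the observation with $i+1$ in place of $i$ when $i<L$, the path first enters level $i+1$ through the up-edge of $(y_i;u_{i+1},\dots,u_L)$.

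The position changes only when a whole link is crossed, and then it changes by one edge of $H$. So between its first arrivals at levels $i$ and $i+1$, the path crosses at least $\dist_H(y_i,u_i(x))$ links. Call level $i$ \emph{cheap} if this distance is less than $r$.

Now choose a leaf $s$ uniformly at random and a path from $R_{s,t}$. We show below that each level $i\in\{1,\dots,L\}$ is cheap with probability at most $1/2$. The path then crosses at least $Lr/2$ links in expectation, each of $h/2$ hops, which proves the lemma.

\medskip
\textbf{Two demands.} Fix $i$. Write $\sigma=(\sigma',\tau)$ with $\sigma'=(u_1,\dots,u_i)$ and $\tau=(u_{i+1},\dots,u_L)$. Let $\pi(y\mid x,\sigma)$ be the probability that the route from $(x;\sigma)$ has $y_i=y$. Fix $y$ and $\tau$, and let $e$ be the up-edge of $(y;\tau)$. The route from $(x;\sigma',\tau)$ uses $e$ with probability at least $\pi(y\mid x,\sigma',\tau)$.

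For the first demand, choose for every $x\in Y$ a tuple $\sigma'$ that maximizes this last quantity, and send one unit from $(x;\sigma',\tau)$ to $t$. These leaves lie in different trees, so the demand is $h$-disjoint. The load on $e$ gives
\begin{equation}\label{eq:d1}
\sum_{x\in Y}\max_{\sigma'}\pi(y\mid x,\sigma',\tau)\le A/4.
\end{equation}

For the second demand, fix any $\sigma'$ and send $A$ units from $(x;\sigma)$ to $t$ for every $x\in C_y$. By expansion and Hall's theorem, each $x\in C_y$ can be assigned $A$ points of $N_\sigma[\{x\}]$ so that no point is assigned twice. The unit assigned to $v$ crosses the link from $x$ to $v$, unless $v=x$, and then climbs the tree of $v$. These paths are edge-disjoint and have at most $h$ hops. The load on $e$, divided by $A$, gives
\begin{equation}\label{eq:d2}
\sum_{x\in C_y}\pi(y\mid x,\sigma',\tau)\le1/4.
\end{equation}

\textbf{Averaging.} The probability that level $i$ is cheap is the average, over uniform $y$ and $\tau$, of
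\[
\sum_{x\in Y}\E_{\sigma'}\Big[\pi(y\mid x,\sigma',\tau)\cdot\one{\dist_H(y,u_i(x))<r}\Big].
\]
By separation and \eqref{eq:d1}, the terms with $x\notin C_y$ contribute at most $(1/A)(A/4)=1/4$. By \eqref{eq:d2}, the other terms contribute at most $1/4$.
\end{proof}

\subsection{A lock system from matrices}\label{sec:matrices}
\begin{lemma}\label{lem:matrices}
For all integers $L\ge1$ and $b\ge8$, there is a $(2^{2bL},L,L)$-lock system with $|Y|=2^{64bL^2}$ and $|U|=2^{8bL}$.
\end{lemma}
\begin{proof}
Let $q=2^b$, and note that $8L\le2^{8L}\le q^L$. Let $Y$ be the set of $8L\times8L$ matrices over $\F_q$. Two matrices are adjacent in $H$ if they differ in exactly one row. Each column vector $u\in\F_q^{8L}$ gives a lock, with $u(x)=\{x':x'u=xu\}$. Let $C_y=\{x:\rank(x-y)\le4L\}$.

\medskip
\textbf{Separation.} If $\dist_H(y,u(x))<L$, then $(x-y)u$ has fewer than $L$ nonzero entries. There are at most $2^{8L}q^L\le q^{2L}$ such vectors. For $x\notin C_y$ and uniform $u$, the vector $(x-y)u$ is uniform on a space with more than $q^{4L}$ elements. So the probability is at most $q^{-2L}$.

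\medskip
\textbf{Expansion.} Fix $\sigma=(u_1,\dots,u_L)$ and $S\subseteq C_y$. For each $x\in S$, choose an index $j(x)$ such that row $j(x)$ of $x-y$ lies in the span of the other rows. At least $q^{7L}$ row vectors are orthogonal to all of $u_1,\dots,u_L$. Adding any of them to row $j(x)$ of $x$ produces a matrix $v\in N_\sigma[\{x\}]$.

A given $v$ is produced by at most $8L\cdot q^{4L}\le q^{5L}$ matrices $x\in S$. Indeed, $v$ and $j(x)$ determine all other rows of $x-y$, and the remaining row lies in their span, which has dimension at most $4L$. Hence $|N_\sigma[S]|\ge q^{2L}|S|$.
\end{proof}

\subsection{A lock system from subdivided expanders}\label{sec:expanders}
The matrix system has $A\ge2^{L}$, which is too large when $\alpha$ is polylogarithmic. We replace it by a product of small graphs that expand slowly. We use the following known fact (see~\cite{Bol}). There is a constant $\varphi>0$ such that, for every large even $n_0$, some $3$-regular graph on $n_0$ nodes has at least $\varphi|S|$ edges leaving each set $S$ of at most $n_0/2$ nodes.

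\begin{lemma}\label{lem:block}
For every integer $\ell\ge2$, there are an integer $M=\Theta(\ell)$ and a graph $\Gamma$ on $q\le\ell^{O(1)}$ nodes such that:
\begin{enumerate}
\item every set $S$ of at most $q/2$ nodes has $|N[S]|\ge(1+1/M)|S|$;
\item for every node, at most $q/20$ nodes are at distance less than $\ell\lceil\log\ell\rceil$ from it.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a=\lceil\log\ell\rceil$. Take a graph as above with $n_0=C\cdot5^a$, where $C\ge40$ is a large even constant. Form $\Gamma$ by replacing each edge with a path of $\ell$ edges, called a \emph{strand}. Then $n_0\ell\le q\le\ell^{O(1)}$, and a strand has at most $2\ell$ nodes.

For the first claim, suppose $z$ edges of $\Gamma$ leave $S$. Let $T$ be $S$ or its complement, chosen to contain at most half of the original nodes. Then $T$ contains at most $z/\varphi$ original nodes. Every node of $T$ lies on a strand that ends at one of these or contains an edge leaving $S$. Therefore
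\[
|S|\le|T|\le2\ell\,(3/\varphi+1)\,z.
\]
Since $|N[S]\setminus S|\ge z/3$, we can take $M=\lceil6\ell(3/\varphi+1)\rceil$.

For the second claim, note that each strand meets four others. A shortest path of length less than $a\ell$ that starts on a given strand changes strand at most $a$ times. All such paths therefore stay within $5^a$ strands, which have at most $2\ell\cdot5^a\le q/20$ nodes in total.
\end{proof}

\begin{lemma}\label{lem:product}
For all integers $\ell\ge2$ and $m\ge1$, there is a $(2^m,L,r)$-lock system with $L=\Theta(\ell)$, $r=\ell\lceil\log\ell\rceil$, and $\log(|Y|^2|U|^L)=O(m\ell\log\ell)$.
\end{lemma}
\begin{proof}
Take $\Gamma$, $q$, and $M$ from Lemma~\ref{lem:block}. Let $\gamma=1/M$, $L=2M$, and $D=8Mm$. Let $Y=V(\Gamma)^D$, with the $D$ coordinates divided into $m$ groups of size $8M$. Distinct points are adjacent in $H$ if they are equal or adjacent in every coordinate. A lock selects one coordinate from each group and partitions $Y$ by the values of the selected coordinates. Thus $|U|=(8M)^m$, and the size bound follows.

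Given $x$ and $y$, call coordinate $j$ \emph{near} if $\dist_\Gamma(x_j,y_j)<r$. Let $C_y$ be the set of points $x$ with more than $D/2$ near coordinates.

\medskip
\textbf{Separation.} If $\dist_H(y,u(x))<r$, then all coordinates selected by $u$ are near. The probability of this is the product, over the $m$ groups, of the fraction of near coordinates in the group. For $x\notin C_y$ these fractions average at most $1/2$, so their product is at most $2^{-m}$.

\medskip
\textbf{Expansion in one coordinate.} Fix $y$ and a coordinate $j$. Let $X$ be the set of nodes of $\Gamma$ at distance less than $r$ from $y_j$, so $|X|\le q/20$. Give mass $1+\gamma$ to each node of $X$ and mass $1-\gamma/8$ to each other node. We claim that every $S\subseteq V(\Gamma)$ has mass at most $|N[S]|$. For $|S|\le q/2$ this follows from Lemma~\ref{lem:block}. For $|S|>q/2$, the mass is at most
\[
|S|+\gamma\cdot\frac q{20}-\frac\gamma8\cdot\frac{9q}{20}\le|S|.
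\]
By max-flow min-cut, there is a nonnegative matrix $T_j$ on $V(\Gamma)\times V(\Gamma)$, supported on equal or adjacent pairs, whose row sums are these masses and whose column sums are at most one.

\medskip
\textbf{Expansion in the product.} Fix $\sigma\in U^L$. Its locks select at most $Lm=D/4$ coordinates. For each selected coordinate, replace $T_j$ by the identity matrix. Define $T(x,v)=\prod_jT_j(x_j,v_j)$. This matrix is supported on pairs with $v\in N_\sigma[\{x\}]$, and its column sums are at most one.

A point $x\in C_y$ has at least $D/4$ coordinates that are near and not selected, and fewer than $D/2$ that are not near. Using $1+\gamma\ge2^\gamma$ and $1-\gamma/8\ge2^{-\gamma/4}$, its row sum is at least
\[
(1+\gamma)^{D/4}(1-\gamma/8)^{D/2}\ge2^{\gamma D/8}=2^m.
\]
Hence $|N_\sigma[S]|\ge\sum_{x\in S}\sum_vT(x,v)\ge2^m|S|$ for all $S\subseteq C_y$.
\end{proof}

\subsection{Putting it together: choosing the parameters}
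\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{General $\alpha$.} Use Lemma~\ref{lem:product} with $m=\lceil\log\alpha\rceil+2$, so that $A\ge4\alpha$ and $m\le4\log\alpha$. The graph from Lemma~\ref{lem:tower} has $2^{O(\ell\log\ell\cdot\log\alpha)}$ nodes. Take $\ell=\lfloor\varepsilon k/\log k\rfloor$ for a small constant $\varepsilon>0$. Then the graph has at most $2^{k\log\alpha}=n$ nodes, and $\ell\ge2$ if $k_0$ is large. The resulting bound is $Lr/4=\Omega(\ell^2\log\ell)=\Omega(k^2/\log k)$.

\medskip
\textbf{Large $\alpha$.} If $\alpha\ge2^{\sqrt{\log n}}$, then $k\le\log\alpha$. Use Lemma~\ref{lem:matrices} with $L=\lfloor k/1380\rfloor$ and $b=8+\lceil(\log\alpha)/L\rceil$. Then $A=2^{2bL}\ge4\alpha$. The logarithm of the number of nodes is at most
\[
\log(4L)+136\,bL^2\le138\,(9L^2+L\log\alpha)\le1380\,L\log\alpha\le\log n.
\]
The resulting bound is $Lr/4=L^2/4=\Omega(k^2)$.
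\end{proof}

\section{Computational Aspects}\label{sec:comp}
To finish the proof of Theorem~\ref{thm:upper}, we find a scheme and its cover with one linear program of polynomial size, as is done without hop constraints in~\cite{AC}. We may assume that $h<n$ and that all routes are simple. So the routes have at most $\Lambda=\min\{\lfloor\beta h\rfloor,n-1\}$ hops, where $\beta=O(k^2)$ is the hop stretch from Lemma~\ref{lem:weighted}.

\paragraph{Routes:} Form a layered network on $V\times\{0,\dots,\Lambda\}$. It has an arc from $(u,j-1)$ to $(v,j)$ whenever $u=v$ or $\{u,v\}\in E$. For each admissible pair $s,t$, the program contains a unit flow from $(s,0)$ to $(t,\Lambda)$. Let $\phi_{s,t}(e)$ be its total value on the arcs that come from the edge $e$.

\paragraph{Cover:} The program has variables $g_f(e)\ge0$. For each source $s$ and edge $e$, it also has potentials $\psi_{s,e}(v,j)$ for $v\in V$ and $0\le j\le h$, subject to
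\begin{align*}
&\psi_{s,e}(s,0)=0,\qquad\psi_{s,e}(v,j)\le\psi_{s,e}(v,j-1),\\
&\psi_{s,e}(v,j)\le\psi_{s,e}(u,j-1)+g_{\{u,v\}}(e)\quad\text{for }\{u,v\}\in E,\\
&\phi_{s,t}(e)\le\psi_{s,e}(t,h)\quad\text{for admissible }s,t.
\end{align*}
Summing these constraints along a path gives \eqref{eq:cover}. Conversely, given a cover, set $\psi_{s,e}(v,0)$ to a large number for $v\ne s$, and set each later potential to the largest value that the first two lines allow. Then $\psi_{s,e}(t,h)$ is the least value of $\sum_{f\in P}g_f(e)$ over $h$-hop $s$--$t$ paths $P$, so the last line holds.

We minimize $\alpha$ subject to these constraints and $\sum_fc_fg_f\le\alpha c$. By Lemmas~\ref{lem:dual} and~\ref{lem:weighted}, the optimum is $O(k\,n^{1/k})$. Decomposing the layered flows into paths gives the distributions $R_{s,t}$ explicitly, and Lemma~\ref{lem:dual} bounds their congestion. The running time is polynomial in $n$ and the bit length of the capacities.

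\appendix
\section{Proof of Corollary~\ref{cor:cd}}\label{app}
\begin{proof}
\textbf{Upper bound.} Assume $n\ge4$. Apply Theorem~\ref{thm:upper} with $h=T$ and $k=\lceil2\log n/\log\log n\rceil$, and make all routes simple. Since $n^{1/k}\le\sqrt{\log n}=O(k)$, both $\alpha$ and $\beta$ are $O(k^2)$. The dilation is at most $\beta T$. The load $X_f$ of an edge $f$ is a sum of independent indicators with total mean at most $\alpha T$, so $\E[\exp(X_f)]\le\exp(2\alpha T)$. By Jensen's inequality,
\[
\E\big[\max_fX_f\big]\le\ln\sum_f\E[\exp(X_f)]\le2\alpha T+2\ln n=O(k^2)\cdot T.
\]

\textbf{Lower bound.} Take the graph and the value $h$ from Theorem~\ref{thm:lower} with $\alpha=\log^2n$, and let $T=2h$. Suppose $R$ is $\kappa$-competitive for budget $T$. We may assume $2\kappa\le\alpha$, as otherwise we are done.

Repeating an $h$-disjoint demand $h$ times gives a list of packets that can be routed with $\con+\dil\le T$. Under $R$, this list puts expected load at most $2\kappa h$ on each edge. So $R$ routes the original demand with congestion at most $2\kappa\le\alpha$. Theorem~\ref{thm:lower} now gives an admissible pair whose route has expected length $\Omega(\log^2n/(\log\log n)^3)\cdot h$. A single packet for this pair can be routed within the budget, so this expected length is at most $2\kappa h$.
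\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AC} D.~Applegate and E.~Cohen. Making intra-domain routing robust to changing and uncertain traffic demands: understanding fundamental tradeoffs. SIGCOMM 2003.
\bibitem{Azar} Y.~Azar, E.~Cohen, A.~Fiat, H.~Kaplan, and H.~R\"acke. Optimal oblivious routing in polynomial time. \emph{J. Comput. Syst. Sci.} 69(3), 2004.
\bibitem{BL} Y.~Bartal and S.~Leonardi. On-line routing in all-optical networks. ICALP 1997.
\bibitem{Bol} B.~Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9(3), 1988.
\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. STOC 2003.
\bibitem{Filtser} A.~Filtser. Hop-constrained metric embeddings and their applications. FOCS 2021. arXiv:2106.14969.
\bibitem{FZ} A.~Filtser and G.~Zuzic. Trees with benefits: stochastic hop-constrained Ramsey-type embeddings with logarithmic expected distortion. arXiv:2612.11460, 2026.
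\bibitem{GHZ} M.~Ghaffari, B.~Haeupler, and G.~Zuzic. Hop-constrained oblivious routing. STOC 2021. arXiv:2011.10446.
\bibitem{HHZ} B.~Haeupler, D.~E.~Hershkowitz, and G.~Zuzic. Tree embeddings for hop-constrained network design. STOC 2021. arXiv:2011.06112.
\bibitem{HRG} B.~Haeupler, H.~R\"acke, and M.~Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. STOC 2022.
\bibitem{KPR} R.~Kyng, M.~Probst Gutenberg, and T.~Rieder. Random-shift revisited: tight approximations for tree embeddings and $\ell_1$-oblivious routings. arXiv:2510.09124, 2025.
\bibitem{LMR} F.~T.~Leighton, B.~M.~Maggs, and S.~B.~Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica} 14(2), 1994.
\bibitem{Li} J.~Li. Faster parallel algorithm for approximate shortest path. STOC 2020. arXiv:1911.01626.
\bibitem{MMVW} B.~M.~Maggs, F.~Meyer auf der Heide, B.~V\"ocking, and M.~Westermann. Exploiting locality for data management in systems of limited bandwidth. FOCS 1997.
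\bibitem{MT} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. FOCS 2007.
\bibitem{MPX} G.~L.~Miller, R.~Peng, and S.~C.~Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem{Racke} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{RGHZL} V.~Rozho\v{n}, C.~Grunau, B.~Haeupler, G.~Zuzic, and J.~Li. Undirected $(1+\varepsilon)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. STOC 2022.
\end{thebibliography}
\end{document}
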